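# An Optimal $\tilde O(\varepsilon^{-3/2})$ Stochastic Method of Multipliers for the Max-Cut Semidefinite Program

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the semidefinite program with unit diagonal, which includes the Goemans–Williamson relaxation of Max-Cut. To our knowledge, the best nearly linear running time for relative accuracy $\varepsilon$ on a graph with $n$ vertices and $m$ edges is $\tilde O(m/\varepsilon^{3.5})$. Like the accelerated stochastic ADMM of Fang, Cheng and Lin, our algorithm is a stochastic method of multipliers that combines extrapolation with variance reduction and outputs only its last epoch. For every positive semidefinite cost matrix it uses $\tilde O(\varepsilon^{-3/2})$ matrix-vector products. On graphs it runs in time $\tilde O(m+m^{3/4}n^{1/4}\varepsilon^{-3/2})$. We also prove that every randomized algorithm needs $\Omega(\varepsilon^{-3/2}\log n)$ products when $n\ge\mathrm{poly}(1/\varepsilon)$. This determines the matrix-vector complexity in high dimension up to logarithmic factors.

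## 1 Introduction

We consider the following problem and its dual, where $C\succeq0$ is a nonzero $n\times n$ matrix:
$$
\mathrm{OPT}=\max\{\langle C,X\rangle: X\succeq0,\ \operatorname{diag}X=\mathbf 1\}=\min\Big\{\sum_i y_i:\operatorname{Diag}(y)\succeq C\Big\}.\tag{1}
$$
An *$\varepsilon$-solution* is a feasible $X$ with $\langle C,X\rangle\ge(1-\varepsilon)\mathrm{OPT}$.

When $C$ is a quarter of a graph Laplacian, Problem (1) is the relaxation behind the $0.878$-approximation for Max-Cut [2]. For general $C\succeq0$ it gives the $2/\pi$-approximation for Boolean quadratic maximization [3]. It is also widely used in synchronization and community detection.

Large instances call for algorithms that run in time nearly linear in the input size. Arora and Kale [5] achieved this for fixed $\varepsilon$, and Lee and Padmanabhan [6] reduced the dependence on the accuracy to $\varepsilon^{-3.5}$. By comparison, a top eigenvector costs only $\tilde O(\varepsilon^{-1/2})$ matrix-vector products. The correct exponent for Problem (1) has, as far as we know, remained open. Table 1 lists the bounds.

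**Table 1.** Cost of solving Problem (1).

| Measure | Algorithm | Bound |
|---|---|---|
| Time, Max-Cut | Klein–Lu [4] | $\tilde O(nm/\varepsilon^3)$ |
| | Arora–Kale [5] | $\tilde O(m)\cdot\mathrm{poly}(1/\varepsilon)$ |
| | Lee–Padmanabhan [6] | $\tilde O(m/\varepsilon^{3.5})$ |
| | **This paper** | $\tilde O(m+m^{3/4}n^{1/4}/\varepsilon^{1.5})$ |
| Products, any $C\succeq0$ | **This paper** | $\tilde O(1/\varepsilon^{1.5})$ |
| | **Lower bound, this paper** | $\Omega(\log n/\varepsilon^{1.5})$ |

We propose a Stochastic Exponential Method of Multipliers (SEMM). It shares several features with ACC-SADMM [1], a method for linearly constrained convex finite sums. ACC-SADMM combines extrapolation with snapshot-based variance reduction, forms its output from the last epoch, and bounds the constraint residual through the multiplier. We use the first of these ideas in our subproblem solver. SEMM works with the factored form $X=WW^\top$, generating the columns of $W$ a few at a time. Our contributions are as follows.

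- SEMM finds an $\varepsilon$-solution of rank $\tilde O(1/\varepsilon)$ with $\tilde O(\varepsilon^{-3/2})$ products. It needs no eigengap, sparsity or strict complementarity assumption.
- For Max-Cut, SEMM improves on the bound of [6] by a factor $\varepsilon^{-2}$, up to logarithms. Variance reduction gives a further gain on dense graphs.
- No randomized algorithm that accesses $C$ through products can improve the exponent $3/2$.

**Notation.** For a vector $y\ge0$, let $Y=\operatorname{Diag}(y)$, $|y|=\sum_iy_i$ and $A(y)=Y-C$. Inequalities, maxima, quotients and logarithms of vectors are entrywise. $V_i$ is the $i$-th row of $V$, and $\|\cdot\|$ is the Euclidean or spectral norm. We assume $n\ge2$ and $\varepsilon\le1/2$. The symbol $\tilde O$ hides powers of $\log(n/\varepsilon)$, and time is counted in real arithmetic.

## 2 Related Works and Preliminary

### 2.1 First-Order Methods for Problem (1)

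The algorithms of [5, 6] use matrix exponentials estimated by random projection, and [6] applies variance reduction to these estimates. Sketches of constant rank suffice for matrix regret minimization [7, 8], but the resulting SDP bounds depend on a width parameter, which can grow with $n$ here. For the related class of packing and covering linear programs, nearly matching oracle bounds appear in [9].

A second line of work optimizes a low-rank factor directly [10]. Rank $O(1/\varepsilon)$ suffices and is in general necessary [11, 12]. The iteration bounds in [11] grow polynomially with $n$.

### 2.2 Techniques That We Borrow

Our multiplier update is that of the exponential method of multipliers [13]. Quadratic growth of SDP duals, with instance-dependent constants, is used in [14]. Resolvent potentials come from spectral sparsification [15, 16]. Geometrically shrinking proximal steps on fresh samples resemble iterative localization [17].

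The subproblem solver combines SVRG [18] with extrapolation, as [1, 19] do. Its particular form follows Catalyst [20], and its exponent $3/4$ is known from eigenvector computation [21]. The spiked model and the determinant argument in our lower bound are due to Simchowitz, El Alaoui and Recht [22]. We reprove what we need from their work and show how to apply it to Problem (1).

### 2.3 Duality and Relative Entropy

Both problems in (1) are strictly feasible. Fix an optimal pair $X^*,y^*$ and put $A^*=A(y^*)$. Then
$$|y^*|=\mathrm{OPT},\qquad A^*X^*=0,\qquad 0\preceq A^*\preceq Y^*.$$
Let $D(a,y)=\sum_i\big(a_i\log(a_i/y_i)-a_i+y_i\big)$. Fenchel's inequality for $D(\cdot,y)$ reads
$$
\langle\xi,a-y\rangle\le D(a,y)+\sum_iy_i(e^{\xi_i}-1-\xi_i).\tag{2}
$$

We scale $C$ so that $1/(1000n)\le\|C\|\le1$. An explicit matrix can be divided by its trace. With product access, dividing by $100\|Cz\|$ for a standard Gaussian $z$ works with probability at least $0.98$. After scaling, $1/(1000n)\le\operatorname{tr}C\le\mathrm{OPT}\le n$.

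## 3 Our Algorithm

### 3.1 SEMM

The algorithm runs $S$ epochs of $N$ iterations each, so $T=SN$ in total. Its parameters are
$$
\beta=\frac{\varepsilon}{1200},\quad S=1+\Big\lceil2\log\frac{2000n^2}{\beta}\Big\rceil,\quad \ell=\Big\lceil c_0\log\frac n\varepsilon\Big\rceil,\quad N=\Big\lceil\frac{3\cdot10^6\ell^3}{\beta}\Big\rceil,
$$
$$
p=2\ell+1,\qquad b=16\ell^2,\qquad \eta=1/N,\qquad \mu=6p\eta,\qquad \zeta=\eta^2/(2\ell^2).
$$
The absolute constant $c_0$ is large enough that $\ell\ge4S$ and $T(2^{-\ell}+8ne^{-\ell/2})\le0.01$. In particular $\ell\ge100$, $\mu\le10^{-3}$ and $2n\le e^{\ell/2}$.

Each iteration shrinks the multiplier and stores the result as a snapshot $\tilde y$. The snapshot defines
$$
\tilde K=\tilde Y^{-1/2}C\tilde Y^{-1/2},\qquad F=\mu\tilde K(I-\tilde K)^{-1},\qquad \tau_j=2^{-j}\cdot128\mu^2|\tilde y|.
$$
An inner step with index $j$ draws a fresh standard Gaussian $Z\in\mathbb R^{n\times b}$ and sets $B=\sqrt{\tau_j\mu/b}\,\tilde Y^{1/2}F^\ell Z$. From the current multiplier $y$, the primal and dual updates are
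$$
V=\operatorname*{argmin}_{V\in\mathbb R^{n\times b}}\ \sum_iy_ie^{\|V_i\|^2}-\langle V,CV\rangle-2\langle B,V\rangle,\qquad \hat y_i=y_ie^{\|V_i\|^2}.\tag{3}
$$
This subproblem is strongly convex when $Y\succ C$. We only need approximations $\bar V$ and $y^+$ with
$$
\|\bar V-V\|_F\le\zeta,\qquad \hat y\le y^+\le\hat y+\zeta\tilde y.\tag{4}
$$
They are computed by the accelerated variance-reduced solver of Lemma 3.

> **Algorithm 1: SEMM**
>
> 1. Set $y_0=2\cdot\mathbf 1$.
> 2. For $t=0,\dots,T-1$:
>    - Set $\tilde y=e^{-\eta}y_t$ and $y=\tilde y$.
>    - Repeat the following *sweep* $\ell$ times: for $j=0,\dots,2\ell-1$, draw $B$, compute $\bar V,y^+$ satisfying (4), and set $y\leftarrow y^+$.
>    - Set $y_{t+1}=y$.
> 3. Place the blocks $\bar V$ of the last $N$ iterations side by side and normalize each row, replacing a zero row by any unit vector. Call the result $\hat W$.
>
> **Output:** $\hat X=\hat W\hat W^\top$, in factored form.

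### 3.2 Intuition

Suppose that all steps are exact, and let $W$ collect the blocks of the last epoch. Since $N\eta=1$,
$$
\operatorname{diag}(WW^\top)-\mathbf 1=\log(y_T/y_{T-N}).\tag{5}
$$
As in [1], the constraint residual is a displacement of the multiplier. The loss from normalizing rows is quadratic in this residual, so a residual of order $\sqrt\varepsilon$ is enough. Moreover, the dual problem has a growth property with constant one (Lemma 1). Each epoch therefore contracts $D(y^*,y)$ by a constant factor, down to the level $\varepsilon\,\mathrm{OPT}$.

Both the growth property and the convexity of (3) rely on dual feasibility. The difficulty is to preserve feasibility with only $\tilde O(1)$ random vectors per iteration.

Step (3) is an exact proximal step on a sampled barrier, so it may overfit its sample. However, the sampling error in each coordinate is proportional to the correction that this coordinate needs. One step thus halves the expected divergence to the ideal proximal point. The next step uses a fresh sample and half the step size to repair the remainder. After one sweep the remainder is negligible.

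## 4 Convergence Analysis

All proofs are in the Supplementary Material. We begin with the growth property.

**Lemma 1.** *If $Y\succ C$, then $D(y^*,y)\le|y|-\mathrm{OPT}$.*

For $Y\succ C$ define
$$R(y)=\mu C^{1/2}A(y)^{-1}C^{1/2},\qquad \Psi(y)=\operatorname{tr}R(y)^p.$$
Call $y$ *good* if $Y\succ C$, $\Psi(y)\le8$ and $|y|\le e^{\ell/2}$. Let $G_t$ be the sum of $VV^\top$ over the inner steps of iteration $t$. The next lemma analyses one iteration.

**Lemma 2.** *Suppose that $y_t$ is good, and condition on the past. Then:*

*(a) Every multiplier $y$ in iteration $t$ satisfies $A(y)\succeq\frac\mu5Y$.*

*(b) $\Psi(y_{t+1})\le8$ with probability at least $1-2^{-\ell}$.*

*(c) $\mathbb E\big[D(y^*,y_{t+1})+\langle A^*,G_t\rangle\big]\le(1-\frac\eta2)D(y^*,y_t)+\eta\beta\,\mathrm{OPT}$.*

The cost of a step is governed by the following lemma.

**Lemma 3.** *Let $f(x)=\frac12\langle x,Hx\rangle-\langle q,x\rangle+\psi(x)$, where $\sigma I\preceq H\preceq I$, $\sigma>0$, and $\psi$ is convex. Let $x^*$ minimize $f$. Let $\hat H$ be an unbiased estimator of $H$ with $\mathbb E\|(\hat H-H)x\|^2\le\|x\|^2$ for all $x$. For $\lambda,\delta\in(0,1]$, one can find $x$ with $\mathbb E\|x-x^*\|^2\le\delta\|x^*\|^2$ in*
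$$O\big(\sqrt{1+\lambda/\sigma}\,\log^2(2/(\sigma\delta))\big)$$
*rounds. Each round uses one product with $H$, and $O(\lambda^{-2})$ products with samples $\hat H$ and proximal steps on $\psi$.*

Combining the lemmas over all epochs gives the main result.

**Theorem 1.** *For every $C\succeq0$, with probability at least $3/4$, Algorithm 1 returns an $\varepsilon$-solution whose factor has $\tilde O(1/\varepsilon)$ columns. It uses $\tilde O(\varepsilon^{-3/2})$ products with $C$ and $\tilde O(n\varepsilon^{-3/2})$ additional time.*

**Corollary 1.** *For a graph with nonnegative weights, $m$ edges and $n$ non-isolated vertices, an $\varepsilon$-solution of the Max-Cut relaxation can be found with high probability in time*
$$\tilde O\big(m+m^{3/4}n^{1/4}\varepsilon^{-3/2}\big).$$

Finally, the number of products in Theorem 1 is optimal up to logarithmic factors.

**Theorem 2.** *There are absolute constants $\varepsilon_0,c_1>0$ such that the following holds for $\varepsilon\le\varepsilon_0$ and $n\ge\varepsilon^{-c_1}$. Suppose that a randomized algorithm accesses $C$ only through adaptively chosen products $Cv$, and returns an $\varepsilon$-solution with probability at least $3/4$ for every $n\times n$ matrix $C\succeq0$. Then it makes $\Omega(\varepsilon^{-3/2}\log n)$ products in the worst case, whatever the rank of its output.*

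## 5 Discussions

### 5.1 Comparison with ACC-SADMM

The theorem of [1] does not apply directly. In the variable $X$, its proximal step would be a projection onto the semidefinite cone. In the factor $W$, the problem is nonconvex. SEMM keeps the multiplier dual feasible, which makes each primal step convex, and it places extrapolation and variance reduction inside that step.

The last-epoch output is essential to the analysis. If all epochs were averaged, the residual in (5) would become $S^{-1}\log(y_T/y_0)$, which need not be polynomially small in $\varepsilon$.

### 5.2 Indefinite Cost Matrices

The guarantee in [6] is an additive error $\varepsilon\sum_{ij}|C_{ij}|$ for any symmetric $C$. Adding $\sum_j|C_{ij}|$ to each diagonal entry $C_{ii}$ shifts the objective by a constant. The new matrix is positive semidefinite, and its optimum is at most $2\sum_{ij}|C_{ij}|$. So Theorem 1 gives the same guarantee in time $\tilde O((n+\operatorname{nnz}C)\varepsilon^{-3/2})$.

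### 5.3 The Scope of the Results

Theorem 2 concerns product access to general positive semidefinite matrices. It is not a running-time lower bound for explicit graphs, and it does not cover algorithms that only estimate OPT. The constants and logarithmic factors in Theorem 1 are large. We report no experiments and make no claim about practical speed.

## 6 Conclusion

A stochastic method of multipliers with a last-epoch output solves Problem (1) with $\tilde O(\varepsilon^{-3/2})$ matrix-vector products, and this exponent cannot be improved. With variance reduction over the edges, it solves the Max-Cut relaxation in time $\tilde O(m+m^{3/4}n^{1/4}\varepsilon^{-3/2})$.

## Supplementary Material

### A. Proof of Lemma 1

Write $X^*=V^*V^{*\top}$, where $V^*$ has unit rows, and let $A=A(y)$. Since $A^*V^*=0$, we have $AV^*=(Y-Y^*)V^*$. Since $0\preceq A\preceq Y$, we have $AY^{-1}A\preceq A$. Using $\log s\le s-1$,
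$$
D(y^*,y)\le\sum_i\frac{(y_i-y_i^*)^2}{y_i}=\|Y^{-1/2}AV^*\|_F^2\le\langle A,X^*\rangle=|y|-\mathrm{OPT}.\qquad\blacksquare
$$

### B. Proof of Lemma 2

**Step 1: the snapshot.** The eigenvalues of $R(y)$ are $\rho=\mu\kappa/(1-\kappa)$, where $\kappa$ ranges over the eigenvalues of $Y^{-1/2}CY^{-1/2}$. At $y_t$, each $\rho$ is at most $8^{1/p}\le2$. Shrinking replaces $\kappa$ by $\tilde\kappa=e^\eta\kappa$. For $\kappa>0$,
$$
\frac1{\tilde\kappa}-1=e^{-\eta}\Big(1+\frac\mu\rho\Big)-1\ge\frac\mu\rho\Big(1-\frac{3\eta}\mu\Big)=\frac\mu\rho\Big(1-\frac1{2p}\Big).
$$
Hence $\tilde Y\succ C$, and the eigenvalues of $R(\tilde y)$ satisfy $\tilde\rho\le\rho/(1-\frac1{2p})\le4$. It follows that $\Psi(\tilde y)\le16$ and $1-\tilde\kappa=\mu/(\mu+\tilde\rho)\ge\mu/5$. So $C\preceq(1-\mu/5)\tilde Y$. Inner steps only increase $y$, which proves (a).

The $\tilde\rho$ are also the eigenvalues of $F$. Separating those below $1/2$ gives
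$$\operatorname{tr}F^{2\ell}\le2\Psi(\tilde y)+n4^{-\ell}\le33.$$
At most $T$ shrinking steps have occurred, so $\tilde y_i\ge2e^{-S}$. Therefore
$$
|\tilde y|/\min_i\tilde y_i\le e^{3\ell/4}.\tag{6}
$$

**Step 2: a convex upper bound on $\Psi$.** Let $Q=\tilde Y^{1/2}F^{2\ell}\tilde Y^{1/2}$ and $h(a)=\mu\operatorname{tr}[QA(a)^{-1}]$. On $\{a\ge\tilde y\}$, the function $h$ is nonnegative, convex and nonincreasing in each coordinate. In an eigenbasis of $\tilde K$ we find
$$
h(\tilde y)=\sum\tilde\rho^{2\ell}(\tilde\rho+\mu)\le33,\qquad h\big((1+16\mu)\tilde y\big)\le\tfrac{33}{16}.\tag{7}
$$

We claim that
$$
\Psi(a)\le h(a)\qquad\text{for all }a\ge\tilde y.\tag{8}
$$
Let $v$ be a unit eigenvector of $R(a)$ with eigenvalue $\rho$. Since $R(a)\preceq R(\tilde y)$, Jensen's inequality gives $v^\top R(\tilde y)^{2\ell}v\ge(v^\top R(\tilde y)v)^{2\ell}\ge\rho^{2\ell}$. Multiplying by $\rho$ and summing over an eigenbasis gives $\Psi(a)\le\operatorname{tr}[R(\tilde y)^{2\ell}R(a)]$. Now (8) follows from
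$$C^{1/2}R(\tilde y)^{2\ell}C^{1/2}=\tilde Y^{1/2}F^{2\ell}\tilde K\tilde Y^{1/2}\preceq Q.$$

**Step 3: one inner step.** Condition on the current multiplier $y\ge\tilde y$, and write $\tau=\tau_j$. Define $\hat h(a)=\tau^{-1}\operatorname{tr}[B^\top A(a)^{-1}B]$. This function is convex and nonincreasing, and $\mathbb E\hat h=h$. Stationarity in (3) says $A(\hat y)V=B$, so
$$
\log(\hat y/y)=\operatorname{diag}(VV^\top)=-\tau\nabla\hat h(\hat y).\tag{9}
$$

Define the envelope
$$\mathcal E_\tau(y)=\min_{a\ge y}\ \{D(a,y)/\tau+h(a)\},$$
and let $a$ be its minimizer. Because $\nabla h\le0$, the optimality conditions give $d:=\log(a/y)=-\tau\nabla h(a)$, also in coordinates where $a_i=y_i$. Comparing $a$ with $y$ and using (7),
$$\sum_ia_i(d_i-1+e^{-d_i})=D(a,y)\le33\tau_0\le|\tilde y|.$$
If $d_i\ge2$, this implies $y_ie^{d_i}\le|\tilde y|$. By (6), $0\le d_i\le\ell$ for every $i$.

Put $\xi=-\tau\nabla\hat h(a)-d$. Monotonicity of $\nabla\hat h$ and (9) give
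$$
D(\hat y,a)+D(a,\hat y)=\langle\log(\hat y/a),\hat y-a\rangle\le\langle\xi,\hat y-a\rangle.
$$
Applying (2) to the right side yields
$$D(a,\hat y)\le\sum_ia_i(e^{\xi_i}-1-\xi_i).$$

The point $a$ does not depend on the new sample. Hence $\xi_i$ has the law of $d_i(\chi_b^2/b-1)$, and
$$\mathbb Ee^{\xi_i}=e^{-d_i}(1-2d_i/b)^{-b/2}\le e^{2d_i^2/b}.$$
Since $b=16\ell^2$ and $e^{-s}\ge\frac{2-s}{2+s}$ for $s\ge0$,
$$
\mathbb E(e^{\xi_i}-1-\xi_i)\le\frac{4d_i^2}{b}\le\frac{d_i^2}{2(2+d_i)}\le\frac12(d_i-1+e^{-d_i}).
$$
Thus $\mathbb ED(a,\hat y)\le\frac12D(a,y)$.

Let $a'=\max(a,y^+)$. Since $y^+\ge\hat y$, a coordinatewise comparison gives $D(a',y^+)\le D(a,\hat y)$. Also $h(a')\le h(a)$. Using $a'$ as a candidate in the next envelope, we obtain
$$
\mathbb E\,\mathcal E_{\tau/2}(y^+)\le\mathcal E_\tau(y).\tag{10}
$$

**Step 4: one sweep.** Let a sweep start from any $y\ge\tilde y$. The candidate $\max(y,(1+16\mu)\tilde y)$ has divergence at most $\frac12(16\mu)^2|\tilde y|=\tau_0$ from $y$. By (7), $\mathcal E_{\tau_0}(y)\le49/16$. By (10), the final multiplier $w$ of the sweep satisfies $\mathbb E\,\mathcal E_\tau(w)\le49/16$, where now $\tau=4^{-\ell}\tau_0$.

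Let $g=-\nabla h(w)\ge0$. Part (a) gives
$$\sum_iw_ig_i=\mu\operatorname{tr}\big[QA(w)^{-1}\operatorname{Diag}(w)A(w)^{-1}\big]\le\frac5\mu h(w)\le\frac{165}\mu.$$
Together with (6), this shows $\tau g_i\le1$ for all $i$, and
$$\tau\sum_iw_ig_i^2\le128\cdot165^2\cdot4^{-\ell}e^{3\ell/4}\le\tfrac12.$$
Convexity of $h$ and (2) with $\xi=\tau g$ now give
$$\mathcal E_\tau(w)\ge h(w)-\tau\sum_iw_ig_i^2\ge h(w)-\tfrac12.$$
Hence $\mathbb Eh(w)\le4$. Conditionally on its past, each sweep therefore ends with $h\le8$ with probability at least $1/2$. The value of $h$ never increases during the iteration, and there are $\ell$ sweeps. By (8), this proves (b).

**Step 5: progress.** For an inner step, let $u=\operatorname{diag}(VV^\top)$. Since $\hat y_i-y_i\le\hat y_iu_i$,
$$
D(y^*,\hat y)-D(y^*,y)\le\langle u,\hat y-y^*\rangle=\langle A(\hat y)-A^*,VV^\top\rangle=\tau_j\hat h(\hat y)-\langle A^*,VV^\top\rangle.
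$$
We have $\hat h(\hat y)\le\hat h(\tilde y)$, whose expectation is at most $33$. Replacing $\hat y$ by $y^+$ adds at most $\zeta|\tilde y|$ to the divergence. The step sizes of the iteration sum to at most $2\ell\tau_0$.

The shrinking step changes $D(y^*,\cdot)$ by
$$\eta\,\mathrm{OPT}-(1-e^{-\eta})|y_t|\le-\eta(|y_t|-\mathrm{OPT})+\tfrac12\eta^2|y_t|.$$
All error terms together are at most
$$66\ell\tau_0+\tfrac32\eta^2|y_t|\le3\cdot10^6\ell^3\eta^2|y_t|\le\eta\beta|y_t|.$$
Therefore
$$
\mathbb E\big[D(y^*,y_{t+1})+\langle A^*,G_t\rangle\big]\le D(y^*,y_t)-\eta(1-\beta)(|y_t|-\mathrm{OPT})+\eta\beta\,\mathrm{OPT}.
$$
Lemma 1 and $\beta\le1/2$ give (c). $\blacksquare$

### C. Proof of Lemma 3

Let $P(c)=\operatorname{argmin}_x\{f(x)+\frac\lambda2\|x-c\|^2\}$.

**Variance reduction.** A round starts from a snapshot $\tilde x$ and computes $H\tilde x$. With $\gamma=\lambda/8$, it then repeats the following step $\lceil16/\lambda^2\rceil$ times, using fresh samples:
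$$
x\leftarrow\operatorname{prox}_{\gamma\psi}\Big(x-\gamma\big[H\tilde x-q+\hat H(x-\tilde x)+\lambda(x-c)\big]\Big).
$$
The point $P(c)$ is fixed by the noiseless step, and the proximal map is nonexpansive. So the new point $x^+$ satisfies
$$
\begin{aligned}
\mathbb E\|x^+-P(c)\|^2&\le(1-\gamma\lambda)^2\|x-P(c)\|^2+\gamma^2\|x-\tilde x\|^2\\
&\le(1-\gamma\lambda)\|x-P(c)\|^2+2\gamma^2\|\tilde x-P(c)\|^2.
\end{aligned}
$$
A round thus multiplies the mean squared error by at most $e^{-2}+\frac14<\frac12$. Put $\theta=\sqrt{\sigma/(\sigma+\lambda)}$. Starting from $c$, after $O(\log(2/\theta))$ rounds the root mean squared error is at most $\frac{\theta^2}6\|c-P(c)\|$.

**Extrapolation.** The Moreau envelope $f_\lambda$ is $\lambda$-smooth and $\theta^2\lambda$-strongly convex, and $P(c)=c-\nabla f_\lambda(c)/\lambda$. For consecutive iterates $x^-,x$, set
$$
c=x+\tfrac{1-\theta}{1+\theta}(x-x^-),\qquad v=x^-+(x-x^-)/\theta,
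$$
$$
\mathcal L(x,x^-)=\tfrac2\lambda\big(f_\lambda(x)-f_\lambda(x^*)\big)+\theta^2\|v-x^*\|^2.
$$
The standard one-step bound for Nesterov's method [24] states that $\mathcal L(P(c),x)\le(1-\theta)\mathcal L(x,x^-)$.

The function $\sqrt{\mathcal L}$ is $\sqrt2$-Lipschitz in its first argument. Also, $c$ is a convex combination of $x$ and $v$, so $\|c-P(c)\|\le\|c-x^*\|\le\sqrt{\mathcal L}/\theta$. With the approximate $P(c)$ above, each extrapolation step therefore multiplies $\sqrt{\mathbb E\mathcal L}$ by at most
$$1-\theta/2+\sqrt2\,\theta/6\le1-\theta/4.$$
Start from $x=x^-=0$, where $\mathcal L\le2\|x^*\|^2$. Since $\mathcal L\ge\theta^2\|x-x^*\|^2$, the claim follows. $\blacksquare$

### D. Proofs of Theorem 1 and Corollary 1

**All iterates are good.** The point $y_0$ is good, because $\Psi(y_0)\le n\mu^p\le1$. Let $I_t$ indicate that $y_0,\dots,y_{t-1}$ are good, and put $\Delta_t=\mathbb E[I_tD(y^*,y_t)]$. By Lemma 2(c),
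$$
\Delta_{t+1}+\mathbb E[I_{t+1}\langle A^*,G_t\rangle]\le(1-\eta/2)\Delta_t+\eta\beta\,\mathrm{OPT}.\tag{11}
$$
Lemma 1 gives $\Delta_0\le2n$, so $\Delta_t\le2ne^{-\eta t/2}+2\beta\,\mathrm{OPT}$.

The inequality $\log s\le s/2$ gives $|y|\le2D(y^*,y)+2\,\mathrm{OPT}$, and hence $\mathbb E[I_t|y_t|]\le8n$. By Markov's inequality and Lemma 2(b), some iterate fails to be good with probability at most $T(2^{-\ell}+8ne^{-\ell/2})\le0.01$.

**Accuracy.** By the choice of $S$, both $\Delta_{T-N}$ and $\Delta_T$ are at most $3\beta\,\mathrm{OPT}$. Let $W$ collect the exact blocks $V$ of the last epoch. Summing (11) over that epoch gives
$$\mathbb E[I_T\langle A^*,WW^\top\rangle]\le4\beta\,\mathrm{OPT}.$$

For $y_i^*>0$, put $u_i=\log(y_{T,i}/y_i^*)$ and $u_i'=\log(y_{T-N,i}/y_i^*)$. By (4),
$$\|W_i\|^2=1+u_i-u_i'-e_i\qquad\text{with }0\le e_i\le\eta,$$
and the computed row, before normalization, is within $\eta$ of $W_i$.

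Let $\omega(s)=\min(s^2,|s|)$. The function $\sqrt\omega$ is subadditive, and $|\sqrt{1+s}-1|\le\sqrt{\omega(s)}$ for $s\ge-1$. Hence
$$\|\hat W_i-W_i\|\le\sqrt{\omega(u_i)}+\sqrt{\omega(u_i')}+3\eta.$$
Since $\omega(s)\le3(e^s-1-s)$,
$$
\sum_iy_i^*\|\hat W_i-W_i\|^2\le9D(y^*,y_T)+9D(y^*,y_{T-N})+27\eta^2\,\mathrm{OPT}.
$$
Finally, $\operatorname{diag}\hat X=\mathbf 1$ and $0\preceq A^*\preceq Y^*$ give
$$
\mathrm{OPT}-\langle C,\hat X\rangle=\langle A^*,\hat X\rangle\le2\langle A^*,WW^\top\rangle+2\sum_iy_i^*\|\hat W_i-W_i\|^2.
$$
Multiplied by $I_T$, the right side has expectation at most $120\beta\,\mathrm{OPT}=\varepsilon\,\mathrm{OPT}/10$. So $\hat X$ is an $\varepsilon$-solution with probability at least $0.89$. Its factor has $2\ell^2bN=\tilde O(1/\varepsilon)$ columns.

**Cost.** Substitute $x=Y^{1/2}V$ in (3) and halve the objective. The result has the form in Lemma 3, with
$$
H=I-Y^{-1/2}CY^{-1/2},\qquad q=Y^{-1/2}B,\qquad \psi(x)=\tfrac12\sum_i\big(y_ie^{\|x_i\|^2/y_i}-\|x_i\|^2\big).
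$$
Lemma 2(a) allows $\sigma=\mu/5$. The function $\psi$ is convex, and its proximal map requires solving one monotone scalar equation per row. Computing $B$ takes $\ell$ further problems of the same form with $\psi=0$.

It remains to bound the precision. With probability at least $0.99$, every Gaussian block has $\|Z\|_F\le e^\ell$. By (9), $\hat y$ minimizes $D(\cdot,y)+\tau_j\hat h$. Thus (2) with $\xi=\mathbf 1$ gives $|\hat y|\le2|y|+\tau_j\hat h(\tilde y)$. During an iteration that starts from a good point, all of $y_i$, $1/y_i$, $\hat y_i$, $\|B\|_F$ and $\|V\|_F$ are therefore at most $\exp(\ell^{O(1)})$.

Consequently, it suffices to compute $V$ within some $\zeta'=\exp(-\ell^{O(1)})$ and to set $y_i^+=y_i\exp((\|\bar V_i\|+\zeta')^2)$. This ensures (4). The scalar equations are solved by $\ell^{O(1)}$ bisection steps, and their errors enter the contractions of Section C additively.

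Apply Lemma 3 with $\hat H=H$ and $\lambda=1$. Each inner step costs $\tilde O(\mu^{-1/2})=\tilde O(\varepsilon^{-1/2})$ products, with $\tilde O(n)$ additional time per product. There are $2\ell^2T=\tilde O(1/\varepsilon)$ inner steps. We abort any run that exceeds this budget. Including the initial scaling, the total failure probability is below $1/4$. This proves Theorem 1. $\blacksquare$

**Graphs.** If $m\ge n/\varepsilon^2$, we first sparsify. In time $\tilde O(m)$ one can find, with high probability, a graph with $\tilde O(n/\varepsilon^2)$ edges whose Laplacian is within factors $1\pm\varepsilon$ of the original in the semidefinite order [23]. Every objective value changes by at most the same factors. So we may work with $m'\le m$ edges, where $m'=\tilde O(n/\varepsilon^2)$, after rescaling $\varepsilon$ by a constant.

The matrix $K=Y^{-1/2}CY^{-1/2}$ is a sum of $m'$ terms $a_ea_e^\top$, with each $a_e$ supported on two coordinates. Sample $n$ edges independently with probabilities $\|a_e\|^2/\operatorname{tr}K$, and let
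$$\hat K=\frac{\operatorname{tr}K}{n}\sum_{e\text{ sampled}}\frac{a_ea_e^\top}{\|a_e\|^2}.$$
Then $\mathbb E\hat K=K$ and $\mathbb E(\hat K-K)^2\preceq\frac{\operatorname{tr}K}nK\preceq I$.

Apply Lemma 3 with $\hat H=I-\hat K$ and $\lambda=\min(1,\sqrt{n/m'})$. Each round takes time $\tilde O(m')$. At a further logarithmic cost, Markov's inequality makes all solves accurate with probability $0.99$. The run then coincides with one in which failed solves are replaced by exact ones, to which the analysis above applies. The time after sparsification is
$$
\tilde O\Big(\frac{m'}\varepsilon\sqrt{1+\lambda/\varepsilon}\Big)=\tilde O\Big(\frac{m'}\varepsilon+\frac{m'^{3/4}n^{1/4}}{\varepsilon^{3/2}}\Big)=\tilde O\Big(\frac{m'^{3/4}n^{1/4}}{\varepsilon^{3/2}}\Big).
$$
Evaluating an output takes time $\tilde O(m'/\varepsilon)$. Keeping the best of $O(\log n)$ runs proves Corollary 1. $\blacksquare$

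### E. Proof of Theorem 2

Symbols in this section are local to it. Set
$$
r=\lfloor1/\varepsilon\rfloor,\quad k=\lfloor r/2400\rfloor,\quad\delta=k^{-1/2},\quad\theta=1+\delta,\quad\Lambda=\theta+1/\theta.
$$
Then $\frac1{2k}\le\Lambda-2\le\frac1k$. Let $W$ be a GOE matrix with off-diagonal variance $1/n$ and diagonal variance $2/n$. Let $U\in\mathbb R^{n\times r}$ have independent $N(0,1/n)$ entries. The instance is
$$M=W+\theta UU^\top,\qquad C=M+3I.$$
Products with $C$ and with $M$ are equivalent.

Call an event *likely* if it has probability at least $0.99$ once $1/\varepsilon_0$ and $c_1$ are large enough. We use fewer than twenty such events.

We use Bernstein's inequality, Gaussian concentration, singular value bounds for Gaussian matrices, and the Sudakov–Fernique inequality for processes with equal means [26]. We also use the following fact [25]: for an absolute $c>0$, with probability tending to one, $\|W\|\le2+n^{-c}$ and the spectral distribution of $W$ is within Kolmogorov distance $n^{-c}$ of the semicircle law.

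**Step 1: the spectrum.** It is likely that
$$
\|W\|\le2+r^{-2},\qquad\|U\|^2\le1+\delta,\qquad|\lambda_a(M)-\Lambda|\le r^{-2}\quad(a\le r).\tag{12}
$$
To see the last claim, take $z=\Lambda\pm r^{-2}$. Given $W$, the matrix $U^\top(z-W)^{-1}U$ has mean $\frac1n\operatorname{tr}(z-W)^{-1}\cdot I$, and its entries have variance $O(k^2/n)$. It therefore equals $s(z)I+O(r^{-3})$, where $s(z)=(z-\sqrt{z^2-4})/2$.

The number of eigenvalues of $M$ above $z$ equals the number of eigenvalues of $\theta U^\top(z-W)^{-1}U$ above one. Since $s(\Lambda)=1/\theta$ and $-s'=\Omega(1)$ near $\Lambda$, the claim follows. Under (12), $0\preceq C\preceq6I$, and all other eigenvalues of $M$ lie in $[-2-r^{-2},2+r^{-2}]$.

Let $E\in\mathbb R^{n\times r}$ hold the top eigenvectors of $M$, and put $P_\perp=I-EE^\top$. The compression of $M$ to $\operatorname{range}(U)^\perp$ is a GOE matrix of size $n-r$ with the same entry variances as $W$. By interlacing, its eigenvalues $\omega_a$ satisfy $\lambda_{r+a}(M)\le\omega_a$.

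Rotating $W$ and $U$ together preserves their law and both spectra. So the eigenbasis of $M$, taken with random signs, is Haar distributed and independent of both spectra. Replacing each $\lambda_{r+a}(M)$ by $\omega_a$ thus gives a coupling
$$
M\preceq\lambda_1(M)EE^\top+P_\perp W'P_\perp,\tag{13}
$$
where $W'$ is a copy of $W$ independent of $E$. We may also write $E=G(G^\top G)^{-1/2}$, where $G$ is a standard Gaussian matrix with rows $g_i$, independent of $W'$. It is likely that $\|E-G/\sqrt n\|\le r^{-2}$.

**Step 2: the optimal value.** Let $V=\sqrt{n/r}\,E$, and let $\hat V$ have rows $g_i/\|g_i\|$. Since $\mathbb E(\|g_i\|/\sqrt r-1)^2\le2/r$, it is likely that $\|\hat V-V\|_F^2\le n(2/r+O(r^{-2}))$.

The matrix $A=\lambda_1(M)I-M$ satisfies $0\preceq A\preceq5I$, so
$$\langle A,\hat V\hat V^\top\rangle\le2\langle A,VV^\top\rangle+10\|\hat V-V\|_F^2\le n\big(20/r+O(r^{-2})\big).$$
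As $\varepsilon\,\mathrm{OPT}\le6n/r$, every $\varepsilon$-solution $X$ satisfies
$$
\langle M,X\rangle/n\ge\Lambda-30/r\ge\Lambda-1/(80k).\tag{14}
$$

**Step 3: every solution uses $k$ top directions.** For $s\sim\chi_k^2/k$, define
$$\varphi(s)=\min(s,2)-\mathbb E\min(s,2),\qquad v=\mathbb E\varphi(s)^2.$$
Then $|\varphi|\le2$. The tail of $s$ above $2$ is exponentially small in $k$, so for large $k$ we have $1/k\le v\le2/k$ and $\mathbb E[s\varphi^2]\le3v$. Also $\mathbb E[s\varphi]\ge v$, because $\varphi$ and $(s-2)_+$ are both nondecreasing and hence nonnegatively correlated.

For a rank-$k$ orthogonal projector $\Pi$ on $\mathbb R^r$, put $\alpha=1/20$ and
$$
P=E\Pi E^\top,\qquad D=\alpha\operatorname{Diag}\big(\varphi(\|\Pi g_i\|^2/k)\big),\qquad H=D-\tfrac2{\alpha v}DPD.
$$
Bernstein's inequality and the rotational symmetry of $\Pi g_i$ give
$$
\tfrac1n\operatorname{tr}D=O(r^{-2}),\qquad\tfrac1n\operatorname{tr}D^2=\alpha^2v+O(r^{-2}),
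$$
$$
PDP\succeq\big(\alpha v-O(r^{-2})\big)P,\qquad\|PD^2P\|\le3\alpha^2v+O(r^{-2}).\tag{15}
$$
In particular $\|H\|\le8\alpha+O(1/r)\le1/2$. Since $H-D$ has rank at most $k$, the two trace estimates also hold for $H$.

Condition on $G$, and let $h\sim N(0,I/n)$. On the unit sphere, the increments of $x^\top W'x$ have variance at most those of $2h^\top x$. The Sudakov–Fernique inequality gives
$$
\mathbb E\lambda_1(W'-H)\le\mathbb E\max_{\|x\|=1}(2h^\top x-x^\top Hx)\le1+\tfrac1n\operatorname{tr}(I+H)^{-1}\le2-\tfrac1n\operatorname{tr}H+\tfrac2n\operatorname{tr}H^2.
$$
By Gaussian concentration and $\Lambda-2\ge v/4$,
$$
\lambda_1(W'-H)\le2+2\alpha^2v+O(r^{-2})\le\Lambda-\alpha v/2.\tag{16}
$$

For fixed $\Pi$, the concentration estimates used here fail with probability at most $\exp(-n/r^{O(1)})$. When $\|G\|\le2\sqrt n$, all the quantities involved are $n^{O(1)}$-Lipschitz in $\Pi$. A union bound over a net of size $\exp(O(r^2\log n))$ shows that the estimates are likely to hold for all $\Pi$ simultaneously.

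Split a unit vector $x$ into $x_1=Px$, $x_2=(EE^\top-P)x$ and $x_3=P_\perp x$. By (15) and Young's inequality,
$$-(x_1+x_3)^\top D(x_1+x_3)\le-\tfrac{\alpha v}2\|x_1\|^2-x_3^\top Hx_3+O(r^{-2}).$$
Restoring $x_2$ changes the quadratic form of $D$ by at most $2\|D\|\|x_2\|\le\|x_2\|/5$. Combining this with (12), (13) and (16),
$$x^\top(M-D)x\le\Lambda-\tfrac1{40k}+\|x_2\|+O(r^{-2}).$$

Now let $X$ be an $\varepsilon$-solution. Average the last inequality over a spectral decomposition of $X/n$, and use $\langle D,X\rangle=\operatorname{tr}D$. With (14) and Jensen's inequality, this gives
$$\sqrt{\langle EE^\top-P,X\rangle/n}\ge1/(100k).$$
Choose $\Pi$ to project onto the top $k$ eigenvectors of $E^\top XE$. The remaining eigenvalues then sum to at least $n/(100k)^2$. Hence
$$
\lambda_k(E^\top XE)\ge n/r^3.\tag{17}
$$

**Step 4: the information in one product.** This step follows the approach of [22]. Consider any algorithm with $T\le n^{1/4}$ queries, and fix its random bits. We may assume that the queries $v_1,v_2,\dots$ are orthonormal. Let $P_t$ project onto the span of the first $t$, and put $\Phi_t=nU^\top P_tU$. We show that it is likely that
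$$
\det(I+\Phi_T/\sqrt n)\le e^{6\delta T}.\tag{18}
$$

Fix a unit vector $e\in\mathbb R^r$. Put $u=Ue$ and $\phi_t=e^\top\Phi_te$. Condition on $U(I-ee^\top)$, which is independent of $u$, and subtract its contribution from the answers.

By symmetry of $M$, the only new part of answer $t$ lies in the range of $I-P_{t-1}$. Given $u$ and the earlier answers, the compression of $W$ to this range is still GOE. So the new part is Gaussian, with mean $\theta\langle u,v_t\rangle(I-P_{t-1})u$ and covariance $(I-P_{t-1}+v_tv_t^\top)/n$.

Let $L_t$ be the likelihood ratio of the first $t$ answers against the model in which these means are zero. Then $\log L_t=N_t+J_t/2$. Here $N_t$ is a martingale with conditionally Gaussian increments, whose conditional variances sum to $J_t\le\theta^2\|u\|^2\phi_t$.

In the zero-mean model, $P_{t+1}$ is independent of $u$, so $\phi_{t+1}\sim\chi^2_{t+1}$. Since $P_{t+1}$ depends only on the first $t$ answers,
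$$
\mathbb E\,e^{\delta N_t-\delta^2J_t/2}=1,\qquad\mathbb E\big[L_t^{-1}e^{(1-\delta)\phi_{t+1}/2}\big]=\delta^{-(t+1)/2}.
$$
By Markov's inequality, except with probability $2\exp(-n^{1/4})$,
$$(1-\delta)\phi_{t+1}\le(1+\delta)J_t+4n^{1/4}/\delta+(t+1)\log(1/\delta).$$

Take a union bound over $t<T$ and over a $1/n$-net of unit vectors $e$, which has size at most $(3n)^r$. When $\|U\|^2\le1+\delta$, we have $\|\Phi_t\|\le2n$, so passing from the net to the sphere costs an additive $O(1)$. For large $c_1$, all additive terms together are below $6\delta\sqrt n$. As $(1+\delta)^4/(1-\delta)\le1+6\delta$ for small $\delta$, we obtain
$$\Phi_{t+1}+\sqrt nI\preceq(1+6\delta)(\Phi_t+\sqrt nI).$$
The increment $\Phi_{t+1}-\Phi_t$ has rank at most one. So each query multiplies the determinant by at most $1+6\delta$, which proves (18).

**Step 5: conclusion.** Suppose that an algorithm as in the theorem makes at most $T_0\le k^{3/2}\log n$ queries; otherwise there is nothing to prove. We extend it as follows.

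Given its output $X$, form $Z=X^{1/2}\Omega/\sqrt n$ with a standard Gaussian $\Omega\in\mathbb R^{n\times2k}$. Under (17), it is likely that $\sigma_k(E^\top Z)\ge r^{-3/2}$ and $\|Z\|\le r$.

Let $\pi$ be a scaled Chebyshev polynomial of degree $O(\sqrt k\log r)$ such that $|\pi|\le1$ on $[-2-r^{-2},2+r^{-2}]$ and $r^4\le\pi\le r^{O(1)}$ on $[\Lambda-r^{-2},\Lambda+r^{-2}]$. Compute $Z'=\pi(M)Z$ and query its columns. The extended algorithm makes $T=T_0+O(k^{3/2}\log r)\le n^{1/4}$ queries.

For a unit vector $x\in\operatorname{range}(E)$, (12) gives $\theta\|U^\top x\|^2\ge\Lambda-2-2r^{-2}$. Hence $\sigma_{\min}(U^\top E)\ge r^{-1/2}$, and
$$\sigma_k(U^\top Z')\ge r^{-1/2}\cdot r^4\cdot r^{-3/2}-2r\ge1,\qquad\|Z'\|\le r^{O(1)}.$$
Since $P_T\succeq Z'Z'^\top/\|Z'\|^2$, the matrix $\Phi_T$ has $k$ eigenvalues of size at least $n/r^{O(1)}\ge n^{3/4}$.

With positive probability, the algorithm succeeds and all the likely events hold. Then (18) gives $n^{k/4}\le e^{6\delta T}$, that is, $T\ge k^{3/2}(\log n)/24$. For large $c_1$, the added queries account for at most half of this bound. Therefore
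$$T_0\ge k^{3/2}(\log n)/48=\Omega(\varepsilon^{-3/2}\log n).\qquad\blacksquare$$
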